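# A PTAS for Weighted Geometric Set Cover via Planar Supports

Claude

*Autonomous unpublished manuscript*

**Abstract.** We give a randomized polynomial-time approximation scheme (PTAS) for minimum-weight set cover by disks, by pseudodisks, and by halfspaces in $\mathbb R^3$. This answers a question of Mustafa, Raman and Ray. The scheme applies to every set system with hereditary planar supports on both sides. It therefore also handles weighted hitting set and dominating set for pseudodisks, and weighted covering by balls in planar graphs.

## 1. Introduction

We are given a finite set $P$ of points, a family $\mathcal S$ of sets covering $P$, and positive weights $w$ on $\mathcal S$. We seek a cover of minimum weight, denoted $\mathrm{OPT}$. Let $n=|P|+|\mathcal S|$.

**Previous results.** With unit weights, local search gives a PTAS for many geometric families [3, 15, 17]. With general weights, the best known results are these.

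- For disks, pseudodisks and halfspaces in $\mathbb R^3$, the best polynomial-time ratio is a constant, due to Varadarajan [18] and Chan, Grant, Könemann and Sharpe [7]. Constant ratios are also known for dominating sets of pseudodisks [2] and, recently, for regions of bounded piercing degree [4].
- Mustafa, Raman and Ray [14] gave a *quasi*-polynomial scheme for pseudodisks and for halfspaces in $\mathbb R^3$. They posed the existence of a PTAS as an open problem. A PTAS is known for unit squares [9] and unit disks [12].
- For weighted distance-$r$ domination in edge-weighted planar graphs, there is a quasi-polynomial scheme [16]. Browne and Chang [6] gave the first polynomial-time constant ratio in 2026.

**New results.** Call $(P,\mathcal S)$ *doubly planar* if the following two conditions hold. Empty graphs count as connected.

- **(P1)** For every $Q\subseteq P$, one can compute in polynomial time a planar graph on $Q$ in which every $S\cap Q$, $S\in\mathcal S$, induces a connected subgraph.
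- **(P2)** For every $\mathcal F\subseteq\mathcal S$, there is a planar graph on $\mathcal F$ in which, for each point, the sets containing it induce a connected subgraph.

These graphs are called *supports*. Both conditions survive deleting points or sets.

**Theorem 1.** For every fixed $\varepsilon>0$, there is a randomized polynomial-time algorithm that returns a cover of any doubly planar instance, of weight at most $(1+\varepsilon)\mathrm{OPT}$ with probability at least $1/2$.

**Corollary 2.** The following weighted problems have a randomized PTAS:

1. set cover, hitting set and dominating set for non-piercing regions given with their arrangement, including pseudodisks and disks of arbitrary radii;
2. set cover and hitting set for halfspaces in $\mathbb R^3$;
3. covering vertices of an edge-weighted undirected planar graph by balls of arbitrary radii;
4. dominating set for rectangles anchored on one side of a diagonal.

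The exponent of the running time is a very large function of $\varepsilon$.

**The idea.** Bandyapadhyay, Maheshwari, Mehrabi and Suri [3] give a PTAS for the unweighted case of item 4. Following [8, 15], they build a planar bipartite graph on a blue and a red solution, such that every *witness* element is covered by both ends of some edge. They use it to analyze local search. With weights that analysis fails, since one heavy set may have to be traded for many light ones.

We use the same kind of graph for another purpose. Its red vertices are the heavy sets of an optimal cover, and its blue vertices are contracted groups of light sets. Planarity shows that most groups are fenced in by $O(1)$ red sets (Lemma 4), so a dynamic program can name them. A separator lemma that protects all weight scales at once (Lemma 5) produces the groups. The dynamic program finds a constant fraction of the optimal cover almost losslessly and leaves the rest to an $\alpha$-approximation. This improves $\alpha$, and we iterate.

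Throughout, $O(\cdot)$ hides absolute constants.

## 2. Two consequences of (P2)

**Lemma 3.** There is an absolute constant $\gamma$ such that doubly planar instances have a randomized polynomial-time $\gamma$-approximation, and their covering LP has value at least $\mathrm{OPT}/\gamma$.

*Proof.* The *trace* of a point on $\mathcal F\subseteq \mathcal S$ is the family of members of $\mathcal F$ containing it. Suppose every $\mathcal F$ has $O(|\mathcal F|k^{O(1)})$ traces of size at most $k$. Then [7] finds a cover of weight $O(1)$ times the LP value. We check this hypothesis by a standard count (compare [1, 2]).

Let $k\ge2$, and join two sets if they lie in a common trace of size at most $k$. Sample each set with probability $1/k$. Each edge becomes a two-element trace, hence an edge of the sample's support, with probability $\Omega(k^{-2})$. So there are $O(k|\mathcal F|)$ edges. The same bound applies to induced subgraphs, so the graph is $O(k)$-degenerate.

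In a degeneracy order, each nonempty trace of size at most $k$ consists of its first member and some of that member's $O(k)$ later neighbours. No five sets are shattered, since $K_5$ is not planar. The Sauer–Shelah lemma now gives $O(|\mathcal F|k^4)$ traces. ∎

Fix $\mathcal T\subseteq\mathcal S$. Call two points *adjacent* if some set of $\mathcal T$ contains both. This defines the components of any point set.

Let $U\subseteq P$ and $H\subseteq\mathcal S$. A *fence* for a component $C$ of $U\setminus\bigcup H$ is a subfamily of $H$ covering all points of $U\setminus C$ adjacent to $C$. Let $\kappa(U,H)$ be the least number such that every component has a fence of at most that size. Shrinking $U$ or $\mathcal T$ does not increase $\kappa$.

**Lemma 4.** Let $U_1,\dots,U_m$ be disjoint, with no set of $\mathcal T$ meeting two of them. If $\kappa(U_j,H)>k\ge2$ for all $j$, where $k$ is an integer, then $m\le 2|H|/(k-1)$.

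*Proof.* Choose a component $C_j$ of $U_j\setminus\bigcup H$ with no fence of size at most $k$. Let $\mathcal B_j$ consist of the sets of $\mathcal T$ meeting $C_j$. The families $H,\mathcal B_1,\dots,\mathcal B_m$ are disjoint. Take the (P2) support on their union.

Among these sets, a point of $C_j$ lies only in members of $\mathcal B_j$. Since $C_j$ is connected, $\mathcal B_j$ is connected in the support. Contract each $\mathcal B_j$ to a blue vertex, colour $H$ red, and keep the red–blue edges. The resulting simple planar bipartite graph has at most $2(m+|H|)$ edges.

Let $q\in U_j\setminus C_j$ be adjacent to $C_j$. The sets containing $q$ belong to $\mathcal B_j\cup H$, and both kinds occur. They are connected in the support, so some red set containing $q$ is a neighbour of the $j$th blue vertex. Thus the neighbours of that vertex form a fence for $C_j$. Hence $(k+1)m\le2(m+|H|)$. ∎

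## 3. Smooth cuts

The *oscillation* of a function on a set is the largest difference of its values at points of the set where it is defined.

**Lemma 5.** There is an absolute constant $C_0$ with the following property. Let $Q\subseteq P$ and $\mathcal T\subseteq\mathcal S$. Let $u$ be positive weights on $\mathcal T$, let $C_0\max u\le b\le n\min u$, and let $\pi$ be a measure on $\mathcal T$. In expected polynomial time one can find $Z\subseteq\mathcal T$ with $u(Z)\le b$, and $\psi:Q\setminus\bigcup Z\to[0,1]$, such that:

1. the oscillation of $\psi$ on each $S\in\mathcal T$ is at most $30(u(S)/b)^{1/500}$;
2. the sets meeting $\{\psi>0\}$ have measure at most $\frac{39}{40}\pi(\mathcal T)$, and so do the sets meeting $\{\psi<1\}$.

*Proof.* We may assume that $\pi$ is a probability measure. Let $m_0$ be a large absolute constant, $m_{j+1}=m_j^{100}$, and $C_0=m_0^5$. A set $S$ has *level* $j$ if $b/m_{j+1}^5<u(S)\le b/m_j^5$. Its *length* is then $10/m_j$, which is at most $10(u(S)/b)^{1/500}$.

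A *walk* is a sequence $p_0,S_1,p_1,\dots,S_r,p_r$ with $p_{i-1},p_i\in S_i\cap Q$. The $p_i$ are its *junctions*, and its length is the total length of its sets. A set *touches* the walk if it contains a junction. A walk is *short* if its length is at most 10. A short walk has at most $m_j$ sets of level at most $j$.

Given $Z$, let $d$ be the shortest-walk distance using only junctions outside $\bigcup Z$. Call $Z$ *good* if, for every $d$-ball of radius 10, the sets meeting the ball have measure less than $1/200$.

**Step 1: a good $Z$ yields $\psi$.** Suppose each component of $Q\setminus\bigcup Z$ is met by sets of measure less than $1/2$. Divide the components into two groups, each met by measure at most $3/4$. Let $\psi$ be 0 on one group and 1 on the other.

Otherwise, some component $Q'$ is met by measure at least $1/2$. Move the measure of each set meeting $Q'$ to one of its points in $Q'$, and normalize to a probability measure $\nu$. Balls of radius 10 have $\nu$-mass at most $1/100$. It suffices to find $A_0,A_1\subseteq Q'$, each of mass at least $1/20$, at distance at least 1. We can then take
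$$\psi=\min\{1,\max\{0,\,3d(A_0,\cdot)-1\}\}.$$
All lengths are at most $1/3$, so $\psi=0$ on the sets meeting $A_0$, and $\psi=1$ on those meeting $A_1$.

We adapt the level-and-cycle argument of [13]. Fix $o\in Q'$, let $f=d(o,\cdot)$, and let $a$ be a $\nu$-median of $f$. If $\{f\ge a+1\}$ or $\{f\le a-1\}$ has mass at least $1/20$, we are done. So assume that the band $|f-a|<1$ has mass at least $9/10$.

Extend the (P1) support on $Q'$ to a triangulation of the sphere. For each $p$, turn a shortest walk from $o$ to $p$ into a graph walk $\Pi_p$ by routing each step inside its set. Assign each vertex's mass to an incident face. Each face receives at most $3/100$.

For an edge $pq$, the mod-2 cycle $\Pi_p+pq+\Pi_q$ is the boundary of two complementary sets of faces. For some edge, both have mass at least $1/4$. Indeed, suppose not, and let $D_{pq}$ be the one of mass less than $1/4$. For a face $F$, the mod-2 sum of the three sets $D_{pq}$ on its edges has boundary $\partial F$ and mass less than $3/4$. It therefore equals $\{F\}$. Summing over all faces counts each $D_{pq}$ twice, yet gives the set of all faces. This is a contradiction.

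Fix such an edge $pq$. Each vertex off $\Pi_p\cup\Pi_q$ has all its faces on one side, and every graph path between the two sides meets $\Pi_p\cup\Pi_q$. Since $\Pi_p$ follows a shortest walk, its vertices with $|f-a|\le2$ are within distance 5 of each other. The same holds for $\Pi_q$.

Discard all points within distance 1 of these vertices, and all points outside the band. Each side retains mass at least $1/4-2/100-1/10>1/20$. A walk of length less than 1 between the retained sides, routed in the support, would pass a vertex of $\Pi_p\cup\Pi_q$ with $|f-a|\le2$. Its first point would then have been discarded. So the retained sides serve as $A_0,A_1$.

**Step 2: searching for a good $Z$.** If $Z$ is not good, we can compute a *fan*. This consists of a centre $o$, a family of *served* sets of measure at least $1/200$, and a short walk from $o$ to a point of each served set. No junction lies in $\bigcup Z$. We also allow the empty fan, which serves nothing. The *random walk* of a fan is its walk to a set drawn from $\pi$; it is empty if that set is not served.

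Define a procedure $\mathrm{Fan}(j,Z)$.

- If $j$ exceeds the last level, test $Z$. If it is good, record it and return the empty fan. Otherwise return a fan as above.
- If level $j$ is empty, return $\mathrm{Fan}(j+1,Z)$.
- Otherwise run multiplicative weights [10] on the level-$j$ sets for $O(m_j^4\log n)$ rounds. In a round with distribution $\mu$, draw $m_j^4$ independent sets $Z'$ from $\mu$ and call $\mathrm{Fan}(j+1,Z\cup Z')$. The payoff of a set is the probability that it touches the random walk of the returned fan. At the end, return the fan of a uniformly random round.

The regret bound says that every set's average payoff exceeds the average payoff of the distributions $\mu$ by at most $1/(2m_j^2)$.

We run $\mathrm{Fan}(0,\emptyset)$. There are $O(\log\log n)$ levels, and $m_j^5\le n$ at the last one, so this takes polynomial time. Every tested $Z$ has $u(Z)\le\sum_j b/m_j\le b$.

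**Step 3: the walks are spread out.** We prove the following by downward induction on $j$.

> For every $Z$ and $j'\ge j$, each set of level $j'$ touches the random walk of $\mathrm{Fan}(j,Z)$ with probability at most $m_{j'}^{-2}$.

The probability includes the procedure's randomness. For $j'>j$, the statement is inherited from the recursive calls. Put $m=m_j$, and let $\mu(X)$ denote the $\mu$-measure of the sets touching a walk $X$. By the regret bound, it suffices to show that the walk $X$ of each round has $\mathbb E\mu(X)\le1/(2m^2)$, conditionally on earlier rounds. Suppose this fails.

Removing the sets of level at most $j$ breaks $X$ into at most $2m$ subwalks, called *chains*. A chain may be a single junction. Let $X^*$ be the chain maximizing $\mu(X^*)$, and put $\beta=1/(8m^3)$. Then $\mathbb E\mu(X^*)>2\beta$, so $\Pr[\mu(X^*)\ge\beta]\ge\beta$.

We use double sampling, as in [11]. Draw $m^4$ further *ghost* sets from $\mu$. With probability at least $\beta/2$, at least $m/16$ ghosts touch $X^*$. No member of $Z'$ touches it.

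Equivalently, first draw $m^4$ pairs of sets, and then toss a fair coin for each pair to choose its ghost. Fix the $2m^4$ indexed sets so that the conditional probability of the event above is still at least $\beta/2$. The *pattern* of $X^*$ is the set of indices touching it. It is *large* if it has at least $m/16$ elements. A prescribed large pattern occurs with probability at most $2^{-m/16}$, because all its indices must be ghosts.

Repeat the coin tosses, the recursive call and the choice of walk independently $m^{40}$ times. Each of the following holds with probability at least $0.9$.

- At least $m^{37}/32$ patterns are large, by Chebyshev's inequality.
- No large pattern occurs twice.
- No set of one chain touches another chain. By induction, this fails with probability at most $m^{80}\sum_{j'>j}m_{j'}\cdot m_{j'}^{-2}\le2m^{-20}$.

Fix an outcome with all three properties. Chains with distinct patterns then share no junction. Since $m^{37}/32>(2m^4+1)^9$, the Sauer–Shelah lemma shows that the patterns shatter ten indices. Label these by the pairs from $\{1,\dots,5\}$. We obtain five chains, and for each pair of them a set touching exactly that pair.

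In the (P1) support on the junctions of these five chains, each chain is connected and every two chains are joined by an edge. This is a $K_5$ minor, a contradiction.

**Step 4: a good $Z$ is recorded with probability at least $1/2$.** Otherwise the output fan is nonempty with probability at least $1/2$. Take five independent outputs $F_1,\dots,F_5$, and ten independent sets $S_{ab}\sim\pi$ indexed by unordered pairs. By Jensen's inequality, applied twice, all five fans serve all ten sets with probability at least $400^{-50}$.

Let $X_{a,b}$ be the walk of $F_a$ to $S_{ab}$. Let $\mathcal E_{cd}$ consist of $S_{cd}$ and the sets of $X_{c,d}$ and $X_{d,c}$. If $a\notin\{c,d\}$, then $X_{a,b}$ is independent of $\mathcal E_{cd}$. By Step 3, a member of $\mathcal E_{cd}$ touches it with probability $O(1/m_0)$. For large $m_0$, there is therefore an outcome in which everything is served and no such touching occurs.

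Take the (P1) support on the junctions of all twenty walks. The junctions covered by $\mathcal E_{cd}$ form a connected subgraph containing the centres of $F_c$ and $F_d$. A junction of $X_{a,b}$ lies in this subgraph only if $a\in\{c,d\}$. So disjoint pairs give disjoint subgraphs.

This yields a continuous map of $K_5$ to the plane in which disjoint edges have disjoint images, contradicting the van Kampen–Hanani–Tutte theorem. Repeating the search until it succeeds proves the lemma. ∎

To *balance* a measure on points of $Q\cap\bigcup\mathcal T$, we assign each point's mass to one set containing it and apply Lemma 5. Each of $\{\psi>0\}$ and $\{\psi<1\}$ then carries at most $39/40$ of the mass.

## 4. The improvement step: preprocessing

**Proposition 6.** Suppose doubly planar instances have a randomized polynomial-time $\alpha$-approximation, where $1\le\alpha\le\gamma$. Then, for every fixed small $\eta>0$, there is a polynomial-time algorithm whose cover has expected weight at most
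$$\Big(\alpha-\frac{\alpha-1}{\gamma}+O(\eta)\Big)\mathrm{OPT}.$$

This implies Theorem 1. While $\alpha>1+\varepsilon$, take $\eta$ small and use Markov's inequality and repetition to reduce the ratio by $\varepsilon/(2\gamma)$. Starting from Lemma 3, $O(1/\varepsilon)$ such steps suffice.

We now prove the proposition. Call the $\alpha$-approximation the *oracle*. Choose integer constants $t$, then $K$, then $k$, sufficiently large that
$$t^{-\theta}\le\eta,\qquad tK^{-\theta}\le\eta,\qquad tK/k\le\eta,\qquad\text{where }\theta=1/2000.$$
Assume $n$ is large in terms of these constants; otherwise use brute force.

Guess the heaviest set of an optimal cover, scale its weight to 1, and delete heavier sets. Raise all weights below $n^{-2}$ to $n^{-2}$. This loses a factor of at most $1+1/n$, and every cover now weighs at most $n\cdot\mathrm{OPT}$. Repetition makes the failure probability of each oracle call, and of each time-limited use of Lemma 5, exponentially small. We therefore ignore these failures.

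Compute an optimal dual LP solution $z\ge0$ on $P$. It satisfies
$$z(S)\le w(S)\quad(S\in\mathcal S),\qquad \mathrm{OPT}/\gamma\le z(P)\le\mathrm{OPT}.$$
Put
$$L=16^{500},\quad s_i=L^{-i},\quad J=\lceil\log_2\log_2n\rceil,\quad g=J^3,\quad M=4^g,\quad N=\lceil\log^{C_1} n\rceil,$$
where $C_1$ is a large absolute constant.

A set has *class* $i$ if its weight lies in $(s_{i+1},s_i]$. The classes are $0,\dots,I$, with $I=O(\log n)$. Let $\mathcal S_i$ consist of the sets of class at least $i$. The terms *$i$-adjacent*, *$i$-component* and $\kappa_i$ refer to Section 2 with $\mathcal T=\mathcal S_i$.

### Zones

For each $i$, start with the single part $\bigcup\mathcal S_i$, and let $\lambda=\log^{-4}n$. While a part has $z$-mass above $Ns_i$, balance $z$ on it using Lemma 5, with $\mathcal T=\mathcal S_i$, $u\equiv s_i$ and $b=(30/\lambda)^{500}s_i$. Choose $\tau\in[0,1]$ uniformly. Replace the part by $\{\psi<\tau\}$ and $\{\psi>\tau+\lambda\}$, and put $\{\tau\le\psi\le\tau+\lambda\}$ into a set $G_i$.

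The final parts are the *zones of scale $i$*. The recursion has depth $O(\log n)$, and a set of $\mathcal S_i$ meets at most one part at each depth. Consequently:

- each zone has mass at most $Ns_i$;
- each set of $\mathcal S_i$ meets at most one zone;
- each set of $\mathcal S_i$ meets $G_i$ with probability $O(\log^{-3}n)$.

Scale $i$ uses $O(\log n)\,z(P)/(Ns_i)$ cuts. Hence the union $Z^*$ of all the families $Z$, over all scales, has weight $o(\mathrm{OPT})$.

### Ramps

A *ramp* on a zone $A$ of scale $j$ is a pair $(T,\varphi)$, where $T\subseteq\mathcal S_j$ and $\varphi:A\setminus\bigcup T\to[0,1]$. It *captures* $S$ if $\varphi=1$ at all points of $S$ in its domain. It *avoids* $S$ if $\varphi=0$ at all those points. It is *small* if $z(\{\varphi>0\})\le s_j$.

For $S$ of class $j+a$, put $u_j(S)=s_{j+\min(a,g)}\ge w(S)$.

**Lemma 7.** There is an absolute constant $y_0$ such that the following holds. For each zone of scale $j$ and each integer $y\in[y_0,N^2]$, one can compute a list of $2^{O(J^2)}$ ramps, said to have *order* $y$, with these properties.

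- **(R1)** Each has $u_j(T)\le y^{2/3}s_j$.
- **(R2)** Each has oscillation at most $y^{-\theta}16^{-\min(a,g)}$ on every set of class $j+a$, for $a\ge0$.
- **(R3)** For every $Y\subseteq\mathcal S_j$ of size $y$, some ramp captures at least $y/4$ members of $Y$, and either is small or avoids at least $y/4$ members.
- **(R4)** Every set of $\mathcal S_j$ is captured by some small ramp.

*Proof.* We build a tree of ramps with root $(\emptyset,1)$. Let $\Lambda=\lceil\log_2y\rceil+2$, $\sigma=1/(2\Lambda)$ and $b=\sqrt y\,s_j$.

At a node $(T,\varphi)$, apply Lemma 5 to the zone, with $\mathcal S_j$, $u_j$ and $b$. At even depths, let $\pi$ be $u_j$ restricted to $T$. At odd depths, balance $z$ restricted to $\{\varphi>0\}$. Let $(Z,\psi)$ be the result.

The node has one child for each $\psi'\in\{\psi,1-\psi\}$ and $r\in\{0,\dots,\Lambda-1\}$. Let $\chi$ be 0 where $\psi'\le(r+\frac13)\sigma$, 1 where $\psi'\ge(r+\frac23)\sigma$, and linear in $\psi'$ in between. The child is
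$$T'=Z\cup\{S\in T:S\text{ meets }\{\chi>0\}\},\qquad
\varphi'=\begin{cases}\min(\varphi,\chi)&\text{where }\chi>0,\\0&\text{where }\chi=0.\end{cases}$$
This is well defined, because a point outside $\bigcup T'$ with $\chi>0$ is also outside $\bigcup T$.

The set $\{\varphi>0\}$ only shrinks along a branch, and its mass falls by a factor $39/40$ every two steps. Stop at depth $O(\log N)=O(J)$, where all ramps are small. The list consists of all nodes.

Over two steps, $u_j(T)$ becomes at most $\frac{39}{40}u_j(T)+2b$. It therefore never exceeds $81b$, which gives (R1).

On any set, the oscillation of $\varphi'$ is at most the larger of those of $\varphi$ and $\chi$. On a set of class $j+a$, the oscillation of $\chi$ is at most $180\Lambda y^{-1/1000}16^{-\min(a,g)}$. This gives (R2) for large $y_0$.

For (R3), descend the tree while maintaining a family of *retained* sets, all captured by the current ramp. Initially this family is $Y$. Give each retained set the value of $\psi'$ at one fixed point of it, or the value 1 if it has no point in the domain. Choose $\psi'$ so that at least half the values are at least $1/2$.

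Let $n_r$ count the values below $r\sigma$. Some $r<\Lambda$ has $n_{r+1}\le2n_r$, since otherwise $n_\Lambda\ge2^{\Lambda-1}>y$. Move to that child, and retain the sets of value at least $(r+1)\sigma$.

The oscillation of $\psi'$ on any set is at most $\sigma/3$. So the sets still retained are captured, and those of value below $r\sigma$ are avoided from now on. Thus each step retains at least half the sets, and at least half of the dropped sets are avoided.

If the retained count ever falls to $y/2$ or less, the first such node captures at least $y/4$ sets and avoids at least $y/4$. Otherwise we reach a small ramp capturing more than $y/2$. This proves (R3). The same descent for a single set never drops it, which proves (R4). ∎

For each zone, we also list all *capsules*. A capsule combines at most $K$ small ramps of order $t$, by taking the union of their families $T$ and the maximum of their functions. It captures everything they capture and satisfies (R2) with $y=t$. We give it order $t$.

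From now on, "ramp" means a listed ramp or capsule. Each zone has $2^{O(KJ^2)}$ of them.

### Making old cuts permanent

Choose $\tau_0\in(0,1/M]$ uniformly and let $\Gamma=\tau_0+\frac1M\mathbb Z$. Let $\Delta_i$ consist of $G_i$ and all points at which some ramp of scale $i-g$ takes a value within $16^{-g}$ of $\Gamma$.

A set of $\mathcal S_i$ meets at most one zone of scale $i-g$. By (R2), each ramp on that zone puts a point of the set into $\Delta_i$ with probability at most $3M16^{-g}=3\cdot4^{-g}$. Hence
$$\Pr[S\cap\Delta_i\ne\emptyset]=O(\log^{-3}n)\qquad(S\in\mathcal S_i).\tag{1}$$
The same bound holds for each single point.

Let $\Omega_{-1}=P\setminus\bigcup Z^*$. Let $\Omega_i$ consist of the points of $\Omega_{i-1}\setminus\Delta_i$ lying in a zone of scale $i$, and put $\Omega_{I+1}=\emptyset$. The construction guarantees:

**(F)** If $p,q\in\Omega_i$ are $i$-adjacent, they share a zone at every scale $j\le i$. If both lie in the domain of a ramp of scale at most $i-g$, then no element of $\Gamma$ lies between their values, endpoints included.

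## 5. The algorithm

A *window* of a ramp is a set $\{a\le\varphi<a'\}$ with $a,a'\in\Gamma\cup\{\pm\infty\}$. A *frame of scale $i$* is the intersection of $\Omega_i$ with at most $J^5$ windows of ramps whose scales lie in $(i-2g,i]$. Each point lies in $2^{O(J^3)}$ such windows, hence in $2^{O(J^8)}=n^{o(1)}$ frames.

A *state of scale $i$* is a nonempty set $C\cap W'$, where:

- $W$ and $W'$ are frames of scale $i$;
- $D\subseteq\mathcal S$ has at most $K+k+2$ members;
- $C$ is an $i$-component of $W\setminus\bigcup D$.

A state is specified by one of its points, two frames and $D$. So the states can be listed in polynomial time.

Process the states by decreasing scale and, within a scale, by increasing size. For a state $X$ of scale $i$, store the lightest cover obtained by one of these moves.

- **(a)** Call the oracle on $X$.
- **(b)** Choose $\tau\in\Gamma$ and a ramp whose zone contains $X$. Buy the members of $T$ meeting $X$. Solve $X\cap\{\varphi<\tau\}$ and $X\cap\{\varphi\ge\tau\}$ at scale $i$. Both must be proper subsets of $X$.
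- **(c)** Buy at most $K$ sets, leaving $X'\subseteq X$ uncovered. Call the oracle on $X'\setminus\Omega_{i+1}$. Solve each $(i+1)$-component of $X'\cap\Omega_{i+1}$ at scale $i+1$.

To *solve* a subproblem, use its stored cover if it is a state, and call the oracle otherwise.

The output consists of $Z^*$, an oracle cover of $\Omega_{-1}\setminus\Omega_0$, and the solutions of the $0$-components of $\Omega_0$. It is a cover, computed in polynomial time.

## 6. Analysis

Fix an optimal cover and call its sets *red*. We describe a random process that knows the red sets. We then show that the algorithm can imitate every outcome of the process, and bound the expected cost.

### 6.1 The process

The process maintains disjoint point sets called *clusters*, starting with the single cluster $\Omega_{-1}$. To *defer* points is to remove them from the process and leave the uncovered ones to the oracle.

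Let $H_i$ be the family of red sets of class less than $i$. At stage $i$, a point is *live* if it is outside $\bigcup H_i$. Let $Y(U)$ consist of the class-$i$ red sets containing a live point of the cluster $U$.

An *operation* applies a ramp $(T,\varphi)$ of order $y$ to a cluster $U$. It draws a fresh uniform $\tau\in\Gamma\cap(0,1]$ and defines
$$h_a=\frac{\lceil My^{-\theta}16^{-a}\rceil}{M},\qquad B_{-1}=\{\tau\},\qquad B_a=B_{a-1}\cup(B_{a-1}+h_a)\quad(0\le a<g).$$
Thus $B_a\subseteq\Gamma$ and $|B_a|\le2^{a+1}$. The intervals $[x,x+h_a)$, for $x\in B_{a-1}$, are its *guards of age $a$*. To *cut along $B_a$* is to partition points according to the half-open intervals into which $B_a$ divides the values of $\varphi$.

The operation buys $T$ and removes $\bigcup T$ from $U$. If the ramp is small or a capsule, it defers $U\cap\{\varphi\ge\tau\}$. It then cuts what remains along $B_0$.

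The *history* of a cluster is the sequence of operations applied to its ancestors. At stage $i$, an operation from stage $j$ has *age* $i-j$. It is *old* if its age is at least $2g$. A cluster is *guarded* if, for some operation of age $a<g$ in its history, its values lie in a guard of age $a$.

For an operation $o$, let $T^+(o)$ consist of all sets bought by $o$ and by its predecessors in the history.

For $i=0,\dots,I$, stage $i$ has five steps.

1. Defer the live points outside $\Omega_i$. Replace each cluster by its intersections with $A\cap\Omega_i$, for the zones $A$ of scale $i$.
2. Defer a cluster in zone $A$ if its last old operation $o$ exists and $\kappa_i(A\cap\Omega_i,T^+(o))>2$.
3. Cut each cluster along $B_a$, for every operation of age $a\in[1,g-1]$ in its history.
4. While some cluster $U$ has $y=|Y(U)|>K$, do the following. If $y>N^2$, defer $U$. Otherwise apply the ramp on its scale-$i$ zone given by (R3) for $Y(U)$.
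5. For each cluster $U$ with $Y(U)\ne\emptyset$, do the following. If $U$ is unguarded and $\kappa_i(U,H_i)\le k$, buy $Y(U)$. Otherwise apply a scale-$i$ capsule capturing all of $Y(U)$, which exists by (R4).

After an operation in step 4, every surviving part has $|Y|\le3y/4$. So a history contains $O(J)$ operations per stage. After a capsule is applied, the surviving part has $Y=\emptyset$. It follows that a point of a cluster ceases to be live only when a red set containing it is bought.

**Lemma 8.** Every cluster at stage $i$ has $\kappa_i(U,H_i)\le K+k$. After step 4, at most $2|H_i|/(k-1)$ unguarded clusters have $\kappa_i(U,H_i)>k$.

*Proof.* Initially $\kappa=0$, and shrinking a cluster does not increase it. At the end of stage $i$,
$$\kappa_{i+1}(U,H_{i+1})\le\kappa_i(U,H_i)+|Y(U)|,$$
because an old fence together with $Y(U)$ is a new fence. At that time either $Y(U)=\emptyset$, or $\kappa_i\le k$ and $|Y(U)|\le K$. This proves the first claim.

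For the second, by Lemma 4 it suffices to show that no set of $\mathcal S_i$ meets two unguarded clusters. If the two were separated by zones, or by an operation now of age at least $g$, this follows from (F).

Otherwise they were separated by an operation of age $a<g$, so an element of $B_a$ separates their values. Every element of $B_a$ is an endpoint of a guard of age $a$. Both clusters are unguarded, so that whole guard lies between them. Their values differ by more than $h_a$, and (R2) applies. ∎

### 6.2 The algorithm can imitate the process

**Lemma 9.** After step 2 of stage $i$, every $i$-component $C$ of the live part of a cluster $U$ is an $i$-component of $W\setminus\bigcup D$, for some frame $W$ and some $D$ with $|D|\le K+k+2$.

*Proof.* For each operation in the history that is not old, take the window currently containing $U$. There are $O(gJ)\le J^5$ of these. They define a frame $W\supseteq U$. Let $T^+$ be $T^+(o)$ for the last old operation $o$, or the empty family if there is none.

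Let $q\in W\setminus C$ be $i$-adjacent to $p\in C$.

Suppose $q\notin\bigcup T^+$. By (F), no zone partition or old operation separated $q$ from $p$. Since $q\in W$, no other operation did either. Thus $q\in U$. By Lemma 8, at most $K+k$ members of $H_i$ cover all such $q$.

Suppose instead that $q\in\bigcup T^+$. Then $q\in A\cap\Omega_i$, where $A$ is the zone of $U$. The set $C$ lies in one component of $(A\cap\Omega_i)\setminus\bigcup T^+$. Since $U$ survived step 2, at most two members of $T^+$ cover all such $q$.

Let $D$ consist of the sets from both cases. None meets $C$, and together they cover every neighbour of $C$ in $W\setminus C$. ∎

If $U'$ descends from $U$ during stage $i$, call the nonempty sets $C\cap U'$ its *pieces*. Each equals $C\cap W'$ for a frame $W'$, so it is a state. The pieces partition the live part of $U'$, and **each set of $\mathcal S_i$ meets at most one piece**.

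The algorithm imitates the process separately on each piece.

- An operation or a cut along $B_a$ is a sequence of moves (b). Moves that change nothing are skipped. Each member of $T$ is paid for at most once per operation, since it meets at most one piece and is disjoint from the pieces in later cuts.
- Deferring a cluster is an oracle call on each piece, or on each live component in step 2.
- Buying $Y(U)$, together with step 1 of the next stage, is move (c). Each piece buys the members of $Y(U)$ that meet it. If $Y(U)$ is empty, the move buys nothing.

Live points at stage $i$ are covered by red sets in $\mathcal S_i$. When points of a cluster are deferred at stage $i$, *charge* once each red set of $\mathcal S_i$ containing a live deferred point. The oracle calls for this deferral cost at most $\alpha$ times the charged weight.

Define three quantities, counting sets with multiplicity:

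- $\mathsf B$ is the weight of the red sets bought as families $Y(U)$ in step 5;
- $\mathsf C$ is the total charged weight;
- $\mathsf W$, the *waste*, is the weight of $Z^*$ and of all bought families $T$, plus the $z$-mass of all deferred points.

The algorithm's cover weighs at most $\mathsf W+\mathsf B+\alpha\mathsf C$. Every point is deferred or lies in a bought set. Since $z(S)\le w(S)$, we have $z(P)\le\mathsf W+\mathsf B$. The cover therefore weighs at most
$$\alpha(\mathsf B+\mathsf C)-(\alpha-1)z(P)+\alpha\mathsf W.\tag{2}$$

### 6.3 Red sets are rarely duplicated

Fix the preprocessing and a red set $S$ of class $i$. We track *fragments* of $S$ until the end of stage $i$, starting with the single fragment $S\cap\Omega_{-1}$.

When an operation at stage $j=i-a$ is applied to a fragment's cluster, immediately cut the fragment along $B_{\min(a,g-1)}$. This anticipates all cuts that the operation makes up to stage $i$. Zones never split $S$, so each fragment stays in one cluster. Fragments lose removed points, and become final if they are deferred or become empty. The remaining fragments become final at the end of stage $i$. Let $m(S)$ count the final fragments.

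Consider an operation of order $y$. Each element of its sets $B_r$ falls in a given interval of length $\omega$ with probability at most $\omega+1/M$. By (R2), conditionally on the past, it creates from a given fragment at most
$$x=2y^{-\theta}8^{-a}+2^{1-g}$$
extra fragments in expectation.

Within a stage, the orders used in step 4 exceed $K$ and decrease geometrically along a history. A history has $O(J\log n)$ operations in total. Hence, along any history, the sum of $x$ over step-4 operations is at most some $\xi=O(K^{-\theta})$. The sum over all operations is at most some $\zeta=O(K^{-\theta}+t^{-\theta})=O(\eta)$.

Give a fragment the value $\exp(\zeta-\sum x)$, summing over the operations it has undergone. Since $(1+x)e^{-x}\le1$, the total value is a supermartingale. Every value is at least 1, so
$$\mathbb E\,m(S)\le e^\zeta=1+O(\eta).\tag{3}$$
Likewise, any fragment has at most $e^\zeta\le2$ final descendants in conditional expectation.

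We also bound the number of guarded clusters meeting $S$. When a step-4 operation with $a<g$ cuts a fragment, *mark* the resulting fragments lying in guards of age $a$. The fragment meets such a guard with probability at most $x$, so at most $2x$ fragments are marked in expectation. The sum of $x$ over all pairs of a fragment and a step-4 operation applied to it is at most $\xi m(S)$. Thus the expected number of final fragments descending from marked ones is $O(\xi)$.

Clusters that survive a capsule have $\varphi<\tau$, so they never lie in its guards. Therefore
$$\mathbb E[\text{number of guarded clusters meeting }S\text{ at step 5 of stage }i]=O(K^{-\theta}).\tag{4}$$

Each purchase of $S$ counted in $\mathsf B$, and each charge to $S$ outside step 1, uses a different final fragment. Step 1 of stage $j\le i$ charges $S$ at most $m(S)$ times. It does so only if $S$ meets $\Delta_j$, because live points of $\Omega_{j-1}\setminus\Omega_j$ lie in $\Delta_j$.

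Bound (3) holds for every outcome of the preprocessing. Combining it with (1) gives
$$\mathbb E[\mathsf B+\mathsf C]\le(1+O(\eta))\mathrm{OPT}.\tag{5}$$

### 6.4 The waste is small

**Preprocessing and step 1.** We have $w(Z^*)=o(\mathrm{OPT})$. By (1) for single points, the expected mass of $\bigcup_i\Delta_i$ is also $o(\mathrm{OPT})$.

**Step 2.** By (R1), each operation buys at most $N^2L^g$ sets. So $|T^+(o)|=O(J\log n)N^2L^g$. Let $o$ be an operation of stage $j$. By Lemma 4, at most $2|T^+(o)|$ zones of any one scale satisfy the deferral condition for $o$. The mass deferred because of $o$ is thus at most
$$\sum_{i\ge j+2g}2|T^+(o)|\,Ns_i=O(J\log n)N^3L^{-g}s_j\le s_j.$$
We add this $s_j$ to the cost of $o$ below.

**Step 4.** Treating a cluster with $|Y(U)|=y$ at stage $i$ wastes at most $3y^{2/3}s_i$. This includes the case $y>N^2$, since the cluster has mass at most $Ns_i$. Assign $3y^{-1/3}s_i$ to one fragment in $U$ of each member of $Y(U)$.

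Along a history, these amounts sum to $O(K^{-1/3})s_i$. A class-$i$ set has weight at least $s_i/L$, and $L$ is an absolute constant. By (3), the expected total is $O(K^{-1/3})\mathrm{OPT}$.

**Step 5.** A capsule wastes at most $3ts_i$ per member of $Y(U)$. By (4), guarded clusters contribute $O(tK^{-\theta})\mathrm{OPT}$ in expectation. By Lemma 8, unguarded clusters contribute at most
$$\sum_i\frac{2|H_i|}{k-1}\cdot3tKs_i=O(tK/k)\,\mathrm{OPT}.$$
Here we used that a red set $S$ of class $j$ contributes $\sum_{i>j}s_i\le2w(S)$ to $\sum_i|H_i|s_i$.

Altogether, $\mathbb E\,\mathsf W=O(\eta)\mathrm{OPT}$. Substituting this, (5), and $z(P)\ge\mathrm{OPT}/\gamma$ into (2) proves Proposition 6, and hence Theorem 1. ∎

## 7. Proof of Corollary 2

**1. Non-piercing regions.** A family of connected regions is non-piercing if the difference of any two is connected. Raman and Ray [17] prove the following for any two such families, either of which may consist of points. There is a planar graph on the first family in which the regions meeting any one member of the second induce a connected subgraph. It is computable in time polynomial in the size of the arrangement. Applying this to subfamilies, in both directions, gives (P1) and (P2) for all three problems.

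**2. Halfspaces.** Consider set cover first. If the optimal halfspaces cover $\mathbb R^3$, then at most four of them do by Helly's theorem, and we enumerate. Otherwise guess a cell of the arrangement outside their union, put the origin there, and discard the halfspaces containing it. For hitting set, guess and buy one optimal point, make it the origin, and discard the halfspaces containing it.

In both cases incidence now has the symmetric form $\langle a,p\rangle\ge1$. So it suffices to build a planar support on a finite point set for halfspaces missing the origin. Perturb to general position without changing incidences. For at most four points, use the complete graph.

Otherwise start with the edge graph of the convex hull of the points and the origin. The hull vertices in any halfspace induce a connected subgraph. Every remaining point lies in a tetrahedron spanned by the origin and a facet $abc$.

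In each such tetrahedron, take the point $p$ closest to the plane $abc$ and join it to $a,b,c$ inside that face. A halfspace containing $p$ but not the origin contains one of $a,b,c$, so connectivity is preserved. The other points lie in the three tetrahedra spanned by the origin and the new faces. Recurse, and finally delete the origin.

**3. Planar balls.** We use the Voronoi construction of [6]. Attach each chosen site to the graph as a leaf, and contract the Voronoi cells of the leaves, breaking ties consistently. The result is planar.

On a shortest path from a site $a$ to a vertex $v$, every vertex belongs to the cell of a site at least as close to $v$ as $a$ is. So the sites within any given distance of $v$ induce a connected subgraph. Taking the points as sites, with equal leaf lengths, gives (P1). Taking the balls as sites, with leaf length $1+r_{\max}-r$ for radius $r$, gives (P2).

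**4. Anchored rectangles.** We extend the drawing in [3]. Order the rectangles by their corners on the diagonal. If $a<b<c<d$, where $a$ meets $c$ and $b$ meets $d$, then $b$ meets $c$.

Fix a subfamily $D$. For every rectangle $v$, list $v$ and its neighbours in $D$ in order. Join consecutive entries by half-circles, above the diagonal up to $v$ and below it afterwards.

Suppose upper arcs $ab$ and $cd$, drawn for $v$ and $v'$, cross with $a<c<b<d$. If $v\le v'$, the property above shows that $c$ meets $v$. If $v>v'$, it shows that $b\in D$ meets $v'$. Both contradict consecutiveness. Lower arcs are symmetric.

Vertices outside $D$ have degree at most two and can be suppressed or deleted. This gives a planar support on $D$. Intersection is symmetric, so both (P1) and (P2) hold. ∎
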